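# Quasipositivity of braids is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n$ there is an algorithm which decides whether a braid with $n$ strings is quasipositive. More generally, quadratic equations are decidable in the mapping class group of every oriented surface of finite type. If such an equation has a solution, then it has one whose length is linear in the length of the constants, with a computable factor. As applications, we decide the realizability of fiberwise arrangements by real pseudoholomorphic curves and the Stein fillability of open books with a given planar page, and we compute commutator length.

## 1. Introduction

A braid $\beta\in B_n$ is *quasipositive* if it is a product of conjugates of the standard generator $\sigma_1$. Rudolph [18] showed that these are the braids traced by algebraic functions without poles. Orevkov [11, 12] reduced the existence of a real pseudoholomorphic curve with a given fiberwise arrangement to the quasipositivity of an explicit braid.

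The usual way to show that a braid is not quasipositive is the Murasugi–Tristram inequality or its multivariate version [5]. Formulas such as those of [16] for iterated torus links supply the signatures which enter this inequality. It is, however, only a necessary condition. To our knowledge, a complete test has been available in three cases:

- $n\le 3$, see [13];
- the exponent sum is at most $2$, see [14];
- $n=4$ and the exponent sum is $3$, see [15].

**Theorem 1.1.** *For every $n$ there is an algorithm which decides whether a given braid in $B_n$ is quasipositive.*

A braid with exponent sum $k\geq 0$ is quasipositive if and only if the equation
$$z_1\sigma_1z_1^{-1}\cdots z_k\sigma_1z_k^{-1}=\beta$$
has a solution. This equation is *quadratic*, that is, each unknown occurs exactly twice. We treat all such equations.

Let $S$ be a compact connected oriented surface with finitely many punctures. Let $\operatorname{Mod}(S)$ be its mapping class group, endowed with a word length. Mapping classes fix the boundary pointwise and may permute the punctures.

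**Theorem 1.2.** *For each $S$ there is a computable function $C(N)$ with the following property. Consider a quadratic system of equations over $\operatorname{Mod}(S)$ with at most $N$ occurrences of unknowns and constants, the constants being of length at most $b$. If it has a solution, then it has a solution in which every unknown has length at most $C(N)(b+1)$. In particular, the solvability of quadratic systems over $\operatorname{Mod}(S)$ is decidable.*

The last assertion follows from the solvability of the word problem, and it contains Theorem 1.1. The function $C$ involves finitely many constants of $S$ which come from the results quoted in §§2 and 6. We do not compute them, so we do not claim that the algorithm depends computably on $S$.

For the equation $zaz^{-1}=a'$, Theorem 1.2 is the linear conjugator bound of Masur–Minsky [10] and Tao [20], which we use. Quadratic equations in hyperbolic groups are treated in [8], and equations in right-angled Artin groups in [7]. Finiteness theorems for subgroups of $\operatorname{Mod}(S)$, such as [6], assume that the subgroups are purely pseudo-Anosov. Here reducible elements cannot be avoided, and they are the main difficulty.

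The proof is a shortening argument in the spirit of Rips and Sela [17]. Suppose that a solution has length $L\gg b$. If its projections to all proper subsurfaces are much shorter than $L$, then it looks like a solution in a tree. It can then be shortened by changes of variables and partial conjugations (Proposition 7.1). In general these moves must be made separately in different subsurfaces; a related idea underlies Sela's higher rank Makanin–Razborov diagrams [19]. We show that the long projections to subsurfaces of least complexity satisfy quadratic systems of their own. Shorter solutions of these systems can all be inserted into the original solution at once (Proposition 8.1). Doing this for each complexity in turn, we obtain a solution of length at most $L/2$.

Background and notation are collected in §§2–3. The auxiliary lemmas are in §§4–6, and the two shortening steps are in §§7–8. Theorem 1.2 is deduced in §9. In §10 we give applications and formulate some questions.

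## 2. Subsurface projections (after Masur and Minsky)

Until §9, the surface $S$ has no boundary. It has genus $g$ and $p$ punctures, and $\xi(S)=3g-3+p\ge1$. We write $G=\operatorname{Mod}(S)$. Curves are simple, essential and non-peripheral.

A *domain* is the isotopy class of an annulus about a curve, or of a complementary component of a (possibly empty) multicurve which is not a pair of pants. The *complexity* $\xi(Y)$ of an annulus is $0$. For any other domain it is defined as for $S$, with boundary circles counted as punctures. For an annulus, $\partial Y$ means its core.

Two distinct domains are disjoint, or nested ($Y\sqsubset Z$), or they *overlap*. A *boundary annulus* of a non-annular domain $Z$ is an annulus about a component of $\partial Z$. It is regarded as disjoint from $Z$. A curve *cuts* $Y$ if its projection to the curve graph $\mathcal C(Y)$ is non-empty. Thus $\partial Z$ cuts $Y$ if and only if $Z\sqsubset Y$ or $Y$ and $Z$ overlap.

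Let $M(Y)$ be the marking graph of $Y$; for an annulus, $M(Y)=\mathcal C(Y)$. The group $G$ acts properly and cocompactly on the locally finite graph $M=M(S)$, whose metric we denote by $d$. We fix $o\in M$ and call $|g|=d(o,go)$ the *length* of $g$. It is comparable to the word length.

For markings $x,y\in M$, let $d_Y(x,y)$ and $D_Y(x,y)$ be the diameters of the unions of their projections to $\mathcal C(Y)$ and to $M(Y)$ respectively. These functions are $G$-equivariant and satisfy the triangle inequality, and $D_S=d$. For $Y\sqsubseteq Z$, the projections to $Y$ factor through $M(Z)$ up to a bounded error. We write $[x,y]_Y$ for a geodesic in $\mathcal C(Y)$ joining the projections of $x$ and $y$.

**Convention.** The symbol $O(\cdot)$ and the words *bounded*, *near* and *large* refer to constants which depend only on $S$. Only finitely many such constants occur, so they can be built into an algorithm.

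We say that $q$ is *between* $x$ and $y$ if its projection is near $[x,y]_Y$ for every $Y$. A multicurve $\Delta$ is *short* at $x$ if $d_Y(x,\Delta)$ is bounded for all $Y$ cut by $\Delta$.

**Theorem 2.1.**

(a) (See [9].) *The graphs $\mathcal C(Y)$ are uniformly hyperbolic.*

(b) (The distance formula, see [10, Thm. 6.12].) *For every large $K$, the number $D_Z(x,y)$ agrees with the sum of those $d_Y(x,y)$, $Y\sqsubseteq Z$, which exceed $K$, up to multiplicative and additive constants depending on $K$ and $S$.*

(c) (Bounded geodesic image [10, Thm. 3.1] and Behrstock's inequality [1].) *If $d_Y(x,y)$ is large and $\partial Y$ cuts $W$, then the projection of $\partial Y$ is near $[x,y]_W$.*

(d) (See [10].) *Any $x,y\in M$ are joined by a hierarchy path. This is an edge path $\gamma$ of length $O(d(x,y)+1)$ such that $\gamma(t')$ is between $\gamma(t)$ and $\gamma(t'')$ whenever $t\le t'\le t''$.*

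(e) (See [4].) *Any three markings have a centroid, that is, a marking which is between each two of them.*

(f) (See [3], [2, §3].) *If $\Delta$ is short at $x$, then $x$ is near a marking whose base contains $\Delta$. Hence only $O(1)$ domains have boundary short at $x$.*

By (b), if $d_Y(p,q)\le d_Y(x,y)+O(1)$ for all $Y\sqsubseteq Z$, then $D_Z(p,q)=O(D_Z(x,y)+1)$. This applies whenever $p$ and $q$ are between $x$ and $y$. We also have $D_W=O(D_Z+1)$ for $W\sqsubseteq Z$.

Let $[t_i,t_i']$, $1\le i\le k$, be intervals with disjoint interiors on a hierarchy path from $x$ to $y$. Then
$$\sum_i D_Z(\gamma(t_i),\gamma(t_i'))=O(D_Z(x,y)+k).\tag{1}$$
Indeed, for $t\le t'$ we have $d_Y(\gamma(t),\gamma(t'))=d_Y(x,\gamma(t'))-d_Y(x,\gamma(t))+O(1)$. So the large ones among the numbers $d_Y(\gamma(t_i),\gamma(t'_i))$ have sum at most $2d_Y(x,y)$, and (b) gives (1).

For an annulus $Z$ about $\alpha$, let $G_Z\subset G$ be generated by the Dehn twist $T_\alpha$. For any other domain, let $G_Z$ consist of the classes supported in $Z$ which fix all punctures. The group $G_Z$ acts coboundedly on $M(Z)$, and the groups of disjoint domains commute. A class supported in a subsurface changes the projection to $Y$ by a bounded amount, provided that $Y$ is disjoint from this subsurface and is not an annulus about one of its boundary curves.

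We also use the signed relative twisting $\operatorname{tw}_\alpha(x,y)\in\mathbb Z$, see [10, §2.4]. Up to bounded errors it has the following properties. Its absolute value is the distance in the annulus about $\alpha$, it is $G$-equivariant, and
$$\operatorname{tw}_\alpha(x,z)=\operatorname{tw}_\alpha(x,y)+\operatorname{tw}_\alpha(y,z),\qquad \operatorname{tw}_\alpha(x,T_\alpha^kx)=k.$$
If $g\alpha=\alpha$, we set $\operatorname{tw}_\alpha(g)=\operatorname{tw}_\alpha(x,gx)$. It follows that, up to bounded errors, this number is independent of $x$, additive in $g$, and invariant under simultaneous conjugation of $g$ and translation of $\alpha$.

## 3. Triangular systems and their deformations

A *triangular system of size $N$* consists of $N$ equations. Each of them says that a product of three letters or their inverses equals $1$. A letter is either an unknown, which occurs twice in the system, or a constant, which occurs once. Different constants may have the same value.

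Every quadratic system becomes triangular if we add unknowns for initial subwords and pad short equations with the constant $1$. A system splits into components which have no unknowns in common. A component without constants has the trivial solution. So we always assume that each component contains a constant.

Fix a solution in a group $\Gamma$, and let $g_i$ be the value of the letter $i$. The *complex of the solution* has vertex set $\Gamma$. It has an edge $(g,i)$ from $g$ to $gg_i$ for each $g\in\Gamma$ and each letter $i$, and a triangle for each $g\in\Gamma$ and each equation. The group $\Gamma$ acts freely on edges and on triangles. An edge labelled by an unknown occurs twice as a side of a triangle, and an edge labelled by a constant occurs once. When $\Gamma$ acts on a marking graph, we place the vertex $g$ at the marking $go$.

A *deformation* is a function $E$ from oriented edges to $\Gamma$ such that:

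- $E(\bar e)=E(e)^{-1}$ and $E(ge)=gE(e)g^{-1}$;
- the product of $E$ around each triangle is $1$;
- $E=1$ on the edges labelled by constants.

**Lemma 3.1.** *If $E$ is a deformation, then $g_i'=E(1,i)\,g_i$ is a solution of the same system. If $e$ is an edge with label $i$ from the marking $x$ to the marking $y$, then $|g_i'|=d(x,E(e)y)$.*

*Proof.* If $g_1g_2g_3=1$, then $g_1'g_2'g_3'=E(1,1)\,E(g_1,2)\,E(g_1g_2,3)=1$. Inverse letters are treated in the same way. The last assertion follows from equivariance. ∎

**Lemma 3.2.** *There is a computable function $A(n)$ with the following property. Let $B$ be an integer matrix with at most $n$ rows and columns and with entries in $[-3,3]$. For every integer vector $v$ there is an integer vector $v'$ with $Bv'=Bv$ and $\|v'\|_\infty\le A(n)\|Bv\|_\infty$.*

*Proof.* There are finitely many such matrices. For each of them, compute a basis of its image and choose preimages of the basis vectors. ∎

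## 4. Light pairs

Fix $\xi$ with $0\le\xi\le\xi(S)$, and let $R\ge1$. A pair of markings $(x,y)$ is *$R$-light* (at level $\xi$) if $D_W(x,y)\le R$ for all domains $W$ with $\xi(W)<\xi$. For $\xi=0$ this condition is empty. In this section $Z$ and $Z'$ denote domains of complexity $\xi$. Two distinct such domains are disjoint or overlap.

**Lemma 4.1.** *Let $(x,y)$ be $R$-light and let a curve $\alpha$ cut $Z$. If $d_Y(x,y)$ is bounded for all $Y\sqsubseteq Z$ cut by $\alpha$, then $D_Z(x,y)=O(R)$. In particular, this holds if $Z'$ overlaps $Z$ and $\partial Z'$ is short at both $x$ and $y$.*

*Proof.* For an annulus there is nothing to prove. Otherwise let $\alpha'$ be a curve in the projection of $\alpha$ to $\mathcal C(Z)$. A domain $Y\sqsubseteq Z$ which is not cut by $\alpha$ is not cut by $\alpha'$. So it is the annulus about $\alpha'$, or $Y\sqsubseteq W$ for a component $W$ of $Z\setminus\alpha'$. This annulus and these components have complexity less than $\xi$, and the distance formula applies. ∎

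**Lemma 4.2.** *There is a constant $A_1$ with the following property. Let $(x,y)$ be $R$-light with $D_Z(x,y)>A_1R$. Then the projection of $\partial Z$ is near $[x,y]_W$ for every $W$ cut by $\partial Z$.*

*Proof.* It suffices to find $Y\sqsubseteq Z$ such that $d_Y(x,y)$ is large and $\partial Y$ cuts $W$. Indeed, $\partial Y\cup\partial Z$ is a multicurve, so its projection to $W$ is bounded, and Theorem 2.1(c) applies.

If $Z\sqsubset W$, any $Y\sqsubseteq Z$ with large $d_Y(x,y)$ will do. If $Z$ overlaps $W$, Lemma 4.1 gives such a $Y$ which is cut by $\partial W$. Since $W$ is not nested in $Z$, it overlaps $Y$. ∎

When the conclusion of Lemma 4.2 holds, we say that $(x,y)$ *visits* $Z$. We shall use the following observation:
$$\text{if $q$ is between $x$ and $y$, and both $(x,q)$ and $(q,y)$ visit $Z$, then $\partial Z$ is short at $q$.}\tag{2}$$
Indeed, a point of $\mathcal C(W)$ which is near both $[x,q]_W$ and $[q,y]_W$ is near $q$.

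**Lemma 4.3.** *There is a constant $A_3$ with the following property. Let $(x,y)$ be $R$-light and let $\gamma$ be a hierarchy path from $x$ to $y$. To each $Z$ with $D_Z(x,y)>A_3R$ one can assign an interval $J_Z=[s_Z,t_Z]$ so that:*

(a) *$\partial Z$ is short at $\gamma(t)$ for $t\in J_Z$;*

(b) *$D_Z(x,\gamma(t))=O(R)$ for $t\le s_Z$, and $D_Z(\gamma(t),y)=O(R)$ for $t\ge t_Z$;*

(c) *the intervals of overlapping domains are disjoint.*

*Moreover, the sum of $D_Z(x,y)$ over all these $Z$ is $O(d(x,y)+1)$.*

*Proof.* All pairs of points of $\gamma$ are $O(R)$-light, and we enlarge $A_1$ so that Lemma 4.2 applies to them. Let $J_Z(A)$ run from the first time when $D_Z(x,\gamma(t))>AR$ to the last time when $D_Z(\gamma(t),y)>AR$. For a fixed $A\ge A_1$ and large $A_3$, this interval is non-empty and satisfies (b). For $t\in J_Z(A)$, both $(x,\gamma(t))$ and $(\gamma(t),y)$ visit $Z$. So (a) follows from (2).

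Let $Z$ and $Z'$ overlap. By Lemma 4.1, the part of $\gamma$ over $J_Z(A_1)\cap J_{Z'}(A_1)$ has diameter $O(R)$ for both $D_Z$ and $D_{Z'}$. If $A_3$ is large, neither interval contains the other. Suppose that $J_Z(A_1)$ begins and ends first. Then $D_Z(\gamma(t),y)=O(R)$ from the beginning of $J_{Z'}(A_1)$ on, with a constant independent of $A_3$. Choose $A_2\geq A_1$ greater than this constant, set $J_Z=J_Z(A_2)$, and take $A_3$ large compared with $A_2$. Then (c) holds.

Finally, (b) gives
$$D_Z(x,y)\le 2D_Z(\gamma(s_Z),\gamma(t_Z))=O(t_Z-s_Z+1).$$
Each time belongs to $O(1)$ intervals by (a) and Theorem 2.1(f). This proves the last assertion. ∎

**Lemma 4.4.** *Let $x,y,z$ be markings which are pairwise $R$-light. For all $Z$, apart from $O(1)$ exceptional ones, one of the numbers $D_Z(x,y)$, $D_Z(y,z)$, $D_Z(z,x)$ is $O(R)$, and the other two differ by $O(R)$.*

*Proof.* Let $m$ be a centroid. Call $Z$ exceptional if at least two of the pairs $(m,x)$, $(m,y)$, $(m,z)$ visit it. Then $\partial Z$ is short at $m$ by (2), so there are $O(1)$ such domains. For any other $Z$, Lemma 4.2 shows that two of the three markings are at $D_Z$-distance $O(R)$ from $m$. The triangle inequality completes the proof. ∎

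## 5. Thin triangles

In this section $\xi=\xi(S)$, so lightness refers to all proper domains. Let $1\le R\le L$ and $\theta=\sqrt{RL}$. We write $[x,y]$ for a geodesic in $M$, and
$$(y|z)_x=\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big).$$
We need a quantitative version of the tree-like behaviour found by Behrstock [1] in the asymptotic cone of $M$.

**Lemma 5.1.** *Let $(x,y)$ be $R$-light with $d(x,y)\le L$. Every marking $q$ between $x$ and $y$ is at distance $O(\theta)$ from $[x,y]$.*

*Proof.* Let $\nu z$ be a centroid of $x,q,z$. In each $\mathcal C(W)$ it is, up to a bounded error, the point of $[x,q]_W$ nearest to $z$. We claim that, for a large constant $A$,
$$d(\nu z,\nu z')>AR\quad\Longrightarrow\quad d(z,\nu z)=O(d(z,z')+1).\tag{3}$$

It suffices to show that $[z,z']_W$ comes near $[x,q]_W$ for every $W$. Indeed, then $d_W(z,\nu z)\le d_W(z,z')+O(1)$, and the distance formula gives (3).

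The pair $(\nu z,\nu z')$ is $O(R)$-light. By Lemma 4.1 there is a domain $Y$ with large $d_Y(\nu z,\nu z')$. If $W\ne S$, we may choose it to be cut by $\partial W$. By hyperbolicity, both $[z,z']_Y$ and $[x,q]_Y$ pass near $\nu z$ and $\nu z'$, while $[z,\nu z]_Y$ and $[z',\nu z']_Y$ are far apart. There are three cases.

- If $Y=W$, we are done.
- If $\partial Y$ cuts $W$, its projection is near both $[z,z']_W$ and $[x,q]_W$ by Theorem 2.1(c).
- If $W\sqsubset Y$, then $\partial W$ is far from one of $[z,\nu z]_Y$ and $[z',\nu z']_Y$. By Theorem 2.1(c), either $d_W(z,\nu z)$ or $d_W(z',\nu z')$ is bounded.

This proves (3).

Let $A'$ be a large constant, and let $z_0$ be the last vertex of $[x,y]$ with $d(z_0,\nu z_0)\le A'\theta$. It exists because $\nu x$ is near $x$. Cut the part of $[x,y]$ from $z_0$ to $y$ into $O(L/\theta)$ pieces of length at most $\theta$. By (3), the images under $\nu$ of the ends of each piece are at most $AR$ apart. Hence $d(\nu z_0,\nu y)=O(RL/\theta)=O(\theta)$. Since $\nu y$ is near $q$, we get $d(z_0,q)=O(\theta)$. ∎

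**Corollary 5.2.** *Let $x,y,z$ be pairwise $R$-light and at pairwise distances at most $L$.*

(a) *Any two vertices of $[x,y]$ form an $O(\theta)$-light pair.*

(b) *For $0\le t\le(y|z)_x$, the points of $[x,y]$ and $[x,z]$ at distance $t$ from $x$ are $O(\theta)$ apart.*

*Proof.* By Lemma 5.1, a marking $q$ between $x$ and $y$ with $d(x,q)=t+O(\theta)$ is $O(\theta)$-close to the point of $[x,y]$ at distance $t$ from $x$. Taking $q$ on a hierarchy path from $x$ to $y$ gives (a).

A centroid $m$ of $x,y,z$ is $O(\theta)$-close to all three sides, so $d(x,m)=(y|z)_x+O(\theta)$. The points of a hierarchy path from $x$ to $m$ are between $x$ and $y$, and also between $x$ and $z$. Taking $q$ on this path gives (b). ∎

## 6. Framed mapping class groups and centralizers

Let $Z$ be a non-annular domain, considered as an abstract compact surface with punctures and with parametrized boundary circles. Let $H=H(Z)$ be the group of isotopy classes of orientation-preserving homeomorphisms which permute the boundary circles and respect their parametrizations. Let $P\subset H$ be the normal subgroup of finite index which fixes each circle and each puncture. Extension by the identity maps $P$ onto $G_Z$.

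Let $Z^\circ$ be the interior of $Z$, regarded as a punctured surface. The kernel of $H\to\operatorname{Mod}(Z^\circ)$ is the free abelian group $T$ generated by the boundary twists, and $T$ is central in $P$. In §§6–7, distances and lengths are measured in $M(Z)$, on which $T$ acts trivially. There are finitely many topological types of $Z$, so our convention on constants remains in force.

**Theorem 6.1.** (Masur–Minsky [10], Tao [20].) *If $a$ and $a'$ are conjugate in $\operatorname{Mod}(Z^\circ)$, then they are conjugate by an element of length $O(|a|+|a'|+1)$.*

For $\xi(Z)=1$ the group is virtually free and the statement is classical.

**Lemma 6.2.** *Suppose that $a\in H$ moves every vertex of a path from $p$ to $q$ in $M(Z)$ by at most $\rho$, where $\rho\ge1$. Then there is $g\in P$ which commutes with $a$ and satisfies $d(p,gq)=O(\rho)$.*

*Proof.* We first work in $\operatorname{Mod}(Z^\circ)$, and denote images by a bar. Choose $u_0,\dots,u_k$ so that the points $u_jo$ are near the successive vertices of the path. The elements $u_j^{-1}\bar au_j$ have length $O(\rho)$. By Theorem 6.1,
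$$u_j^{-1}\bar au_j=s_j^{-1}(u_0^{-1}\bar au_0)s_j,\qquad |s_j|=O(\rho),\qquad s_0=1.$$
Then $z_j=u_js_j^{-1}u_0^{-1}$ commutes with $\bar a$, and $z_jp$ is $O(\rho)$-close to the $j$-th vertex.

Thus $z_k$ is the product of the elements $z_{j-1}^{-1}z_j$, each of which moves $p$ by $O(\rho)$. The quotient $\operatorname{Mod}(Z^\circ)/\bar P$ is finite. So some product $z$ of $O(1)$ of these elements has the same image in it as $z_k$. The element $\bar g=zz_k^{-1}$ lies in $\bar P$, commutes with $\bar a$, and satisfies $d(p,\bar gq)=O(\rho)$.

Lift it to $g\in P$. Then $gag^{-1}=at$ with $t\in T$. Let $m=|H/P|$. We have $ga^mg^{-1}=a^m t'$, where $t'=\prod_{j=0}^{m-1}a^{-j}ta^j$. Hence $g^la^mg^{-l}=a^m(t')^l$ for all $l$.

Embed $Z$ in a closed surface by gluing a one-holed torus to each boundary circle. The twisting of $g^la^mg^{-l}$ about each of these circles is bounded independently of $l$. Therefore $t'=1$. This means that the exponents of $t$ have sum zero over each $a$-orbit of boundary circles. So $t=s\,a^{-1}s^{-1}a$ for some $s\in T$, and $sg$ commutes with $a$. ∎

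## 7. Shortening of light solutions

We keep the notation of §6. An element $g\in H$ is called *$R$-light* if $D_W(o,go)\le R$ for all $W\sqsubset Z$.

**Proposition 7.1.** *Given $N$ and a rational $\eta\in(0,1)$, one can compute $\vartheta=\vartheta(\eta,N)>0$ with the following property. Let $1\le R\le\vartheta L$. Suppose that a triangular system of size at most $N$ over $H$ has a solution in which all letters are $R$-light and have length at most $L$. Suppose also that the constants have length at most $R$. Then the system has a solution with the same images in $H/P$ in which all letters have length at most $\eta L$.*

*Proof.* Suppose that an unknown $u$ occurs in two different equations. After cyclic permutations and inversion they read $uab=1$ and $u^{-1}cd=1$. A *flip* replaces them by $vbc=1$ and $v^{-1}da=1$, where $v$ is a new unknown. It exchanges the two diagonals of a quadrilateral. Flips are reversible and carry solutions to solutions. A flip at most doubles the maximal length and the lightness constant.

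The *type* of a solved system consists of two data: the system, up to renaming and inverting the unknowns, and the images of all letters in $H/P$. Here the constants are treated as named symbols. The number of types is at most a computable $k=k(N)$. Put $\lambda=2^{-k}\eta$.

Suppose that flips and deformations with values in $P$ lead to a solution with all lengths at most $\lambda L$. Such deformations preserve the type. So the last type is connected to the first one by flips, and hence by at most $k$ flips. Performing these flips gives the required solution. It therefore suffices to prove the following assertion.

*There is a computable $\mu=\mu(\lambda,N)>0$ with this property. If $R/L$ is small enough and the maximal length $\ell$ exceeds $\lambda L$, then one flip or one deformation with values in $P$ decreases the sum of the lengths by at least $\mu L$. It does not increase $\ell$, and the new letters are $O(NR^{1/4}L^{3/4})$-light.*

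Indeed, the sum of the lengths is at most $3NL$, so there can be at most $3N/\mu$ steps. We can then compute how small $R/L$ must be at the start in order to stay small enough throughout.

Let us prove the assertion. Put $m=|H/P|$, $A=100Nm$ and $\theta=\sqrt{RL}$. There are at most $3N$ letters. So one of the numbers $w=\frac12\lambda LA^{-j}$, $0\le j\le3N$, has the property that no length lies in $(\ell-w,\ \ell-w/A]$. We take $R/L$ so small that all error terms below are negligible compared with the least of these numbers.

Call an edge *long* if its length exceeds $\ell-w/A$. All other edges have length at most $\ell-w$. Edges labelled by constants are not long. Choose geodesics in $M(Z)$ for all edges, equivariantly.

**Case 1.** *Some triangle $xyz$ has exactly one long side, $xy$.* Its label occurs in two different equations. Let $xyz'$ be the other triangle on this side. By Corollary 5.2(b), the point of $[x,y]$ at distance $(y|z)_x$ from $x$ is within $(x|y)_z+O(\theta)$ of $z$. The same holds for $z'$. Hence
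$$
\begin{aligned}
d(z,z')&\le (x|y)_z+(x|y)_{z'}+|(y|z)_x-(y|z')_x|+O(\theta)\\
&=\max\{d(x,z)+d(y,z'),\ d(y,z)+d(x,z')\}-d(x,y)+O(\theta)\\
&\le 2\ell-w-d(x,y)+O(\theta)\ \le\ d(x,y)-w/2 .
\end{aligned}
$$
So the flip of $xy$ has the required properties.

**Case 2.** *Every triangle has no, two or three long sides.* A *flag* is a long edge together with one of its ends. For a flag $f$ and $0\le t\le w/4$, let $f(t)$ be the point of the geodesic at distance $t$ from its midpoint towards the chosen end.

Let $xy$ and $xz$ be long sides of a triangle. We join their two flags pointing to $x$ by an arc in the triangle. If $yz$ is not long, we also join their two flags pointing away from $x$. If each flag is drawn near its own end, then the arcs are disjoint. Each flag is an endpoint of one arc on each side of its edge. So the arcs form disjoint curves, which are co-oriented by the flags.

For two such long sides we have $(y|z)_x\ge\ell/2-w/A$. If $yz$ is not long, then $(y|z)_x\ge \ell/2+w/2-w/A$. By Corollary 5.2(b), for any joined flags $f$ and $f'$ there is $s$ with $|s|\le w/(2A)$ such that
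$$d(f(t),f'(t+s))=O(\theta)\quad\text{whenever } t,\ t+s\in[w/A,\ w/4].\tag{4}$$

Choose one of the curves, $\kappa$, and a flag $f$ on it. Modulo $H$ there are at most $3N$ arcs, and $H$ acts freely on flags and on arcs. So the stabilizer of $\kappa$ is generated by an element $a$ which shifts $\kappa$ by a period of at most $3N$ arcs. Applying (4) along a period, we find $s$ with $|s|\le w/(50m)$ such that
$$d(af(t),f(t-s))=O(N\theta)\quad\text{for } t\in[w/16,\ 3w/16].$$
Replacing $a$ by $a^{-1}$ if necessary, we assume that $s\ge0$. Put $\theta'=\sqrt{\theta L}=R^{1/4}L^{3/4}$ and $q=f(3w/16)$.

We claim that there are $g\in P$ commuting with $a$ and a point $p=f(t)$ with $w/16\le t\le w/8$, such that
$$d(p,gq)=O(N\theta').\tag{5}$$
If $s\le\theta'$, this follows from Lemma 6.2 with $t=w/16$. If $s>\theta'$, choose a multiple $j$ of $m$ with $w/16\le js\le w/8$. Set $g=a^j$ and $t=3w/16-js$. The accumulated error is $O(jN\theta)$, which is $O(N\theta')$ because $j\le L/\theta'$. This proves the claim.

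For $h\in H$, assign $hgh^{-1}$ to a crossing of $h\kappa$ in the direction of its flags, and assign the inverse to a crossing in the opposite direction. This is well defined because $g$ commutes with $a$. Let $E(e)$ be the ordered product over the crossings on $e$; there are at most two of them. The arcs in each triangle are disjoint, so $E$ is a deformation. Its values lie in $P$.

By (4), the points $p$ and $q$ are $O(N\theta)$-close to points of every flag in one period of $\kappa$. These points come in the same order and are at least $w/16$ apart. By equivariance, each crossing on an edge from $x$ to $y$ thus singles out a segment of $[x,y]$ of length at least $w/16$. Two crossings give segments in opposite halves of $[x,y]$.

By (5), we obtain a path from $x$ to $E(e)y$ as follows. We remove these segments, translate the remaining pieces, and join the pieces by paths of length $O(N\theta')$. So each crossed edge is shortened by at least $w/32$. It becomes $O(N\theta')$-light by Corollary 5.2(a). The other edges do not change, and the assertion is proved. ∎

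## 8. Surgery along subsurfaces

We return to $G$ and $M$.

**Proposition 8.1.** *There is a constant $C_0\geq 1$, depending only on $S$, with the following property. Given $N$ and a rational $\varepsilon\in(0,1)$, one can compute $r=r(\varepsilon,N)\in(0,1)$ such that the following holds for all $L\ge1/r$ and $0\le\xi\le\xi(S)$.*

*Let $(g_i)$ be a solution of a triangular system of size $N$ over $G$. Suppose that $|g_i|\le L$ and that $(o,g_io)$ is $rL$-light at level $\xi$ for every letter $i$. Suppose also that the constants have length at most $rL$. Then there is a solution $(g_i')$ such that*
$$|g_i'|\le C_0L\qquad\text{and}\qquad D_W(o,g_i'o)\le\varepsilon L\quad\text{whenever }\xi(W)\le\xi .$$

It is essential that $C_0$ does not depend on $\varepsilon$.

*Proof.* Put $R=rL$. The letter $Z$ denotes a domain of complexity $\xi$. For an edge $e$ from $x$ to $y$ in the complex of the solution, call $D_Z(x,y)$ the *mass* of the pair $(e,Z)$. Choose hierarchy paths for all edges, and their intervals from Lemma 4.3, equivariantly.

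**Step 1. The choice of scales.** Let $c$ be a large constant and let $\tau=\varepsilon/c$. For $0<\delta\le1$ put
$$n(\delta)=\lceil cN/\delta\rceil,\qquad \eta(\delta)=\tau/n(\delta).$$
Let $F(\delta)>0$ be much smaller than both $\delta$ and $\eta(\delta)$. Step 2 imposes further computable upper bounds on $F(\delta)$, which involve only $n(\delta)$ and $\eta(\delta)$.

Set $\delta_0=1$ and $\delta_{j+1}=F(\delta_j)$ for $j<k=\lceil cN/\tau\rceil$. Finally, take $r$ much smaller than all the numbers $\delta_{j+1}/n(\delta_j)$.

By Lemma 4.3, the masses exceeding $\delta_kL$ have sum $O(NL)$, where one pair is taken from each $G$-orbit. Call a number *exceptional* if it is the mass of a pair $(e,Z)$ such that $Z$ is exceptional, in the sense of Lemma 4.4, for a triangle with side $e$. There are $O(N)$ exceptional numbers.

Hence for some $j$ the numbers $\delta=\delta_j$ and $\delta'=\delta_{j+1}$ have the following properties:

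- the interval $(\delta'L,\delta L]$ contains no exceptional number;
- the masses in this interval, one from each orbit, have sum at most $\tau L$.

Put $n=n(\delta)$ and $\eta=\eta(\delta)$. At most $n$ orbits of pairs have mass at least $\delta L/2$.

Call $(e,Z)$ and $(e',Z)$ *adjacent* if $e$ and $e'$ are sides of one triangle. A pair is *marked* if it can be reached from a pair of mass greater than $\delta L$ by a chain of adjacent pairs, all of mass greater than $\delta'L$. Then:

(i) every marked pair has mass at least $\delta L/2$, so there are at most $n$ marked orbits;

(ii) an unmarked pair adjacent to a marked one has mass at most $\delta'L$;

(iii) on each edge, the masses of unmarked pairs which exceed $\delta'L$ have sum at most $\tau L$;

(iv) no pair on an edge labelled by a constant is marked.

Only (i) needs proof. Take a shortest chain leading to the given pair. Its terms lie in distinct orbits, for otherwise a translate of its initial part would give a shorter chain. All terms but the first have mass in $(\delta'L,\delta L]$. So $Z$ is not exceptional in any triangle crossed by the chain. Since $\delta'L$ is much greater than $R$, Lemma 4.4 shows that consecutive masses differ by $O(R)$. After at most $n$ steps the mass is therefore still at least $\delta L-O(nR)\ge\delta L/2$. Thus the chain has at most $n$ terms, and (i) follows.

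**Step 2. Shortening in each domain.** We construct elements $h_Z(e)\in G_Z$ for all oriented edges $e$, with the following properties:

(v) $h_Z(\bar e)=h_Z(e)^{-1}$ and $h_{gZ}(ge)=gh_Z(e)g^{-1}$, and $h_Z(e)=1$ if $(e,Z)$ is unmarked;

(vi) for each $Z$, the product of $h_Z$ around each triangle is $1$;

(vii) if $(e,Z)$ is marked and $e$ runs from $x$ to $y$, then $D_Z(x,h_Z(e)y)=O(\eta L)$;

(viii) if $\xi\ge1$, then $\operatorname{tw}_\alpha(h_Z(e))=O(\eta L)$ for every curve $\alpha$ of $\partial Z$.

Suppose first that $\xi=0$. Let $v$ be the vector of the numbers $\operatorname{tw}_\alpha(x,y)$, with one oriented representative $(e,Z)$ for each marked orbit, where $\alpha$ is the core of $Z$. Let $B$ be the matrix which takes the signed sum over the marked sides, for each orbit of pairs (triangle, $Z$) having a marked side. It has at most $2n$ rows.

By (ii) and the additivity of twisting, $Bv=O(\delta'L)$. Lemma 3.2 gives $v'$ with $Bv'=Bv$ and $v'=O(A(2n)\delta'L)$. This is $O(\eta L)$ if $F$ is small enough. We set $h_Z(e)=T_\alpha^{\,v'-v}$, using the coordinate which corresponds to $(e,Z)$, and extend by (v).

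Now let $\xi\ge1$. Fix $Z$ and let $\Lambda\subset G$ be its stabilizer. It acts freely on $G$ and coboundedly on $M(Z)$. So there is a $\Lambda$-equivariant map $\varphi:G\to\Lambda$ such that $\varphi(g)o_Z$ is near the projection of $go$, where $o_Z\in M(Z)$ is a base point.

We form a triangular system over $\Lambda$ of size at most $2n$:

- its equations are the $\Lambda$-orbits of triangles which have a side marked for $Z$;
- its unknowns are the $\Lambda$-orbits of edges marked for $Z$;
- its constants are the remaining sides of these triangles, each occurrence being a separate letter.

Give an edge from $g$ to $g'$ the value $\lambda_e=\varphi(g)^{-1}\varphi(g')$. This defines the constants and a solution. Every component of the new system has a constant. Indeed, starting from any triangle and crossing sides, we can reach a side labelled by an original constant, and this side is unmarked by (iv).

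Restrict the values to $Z^\circ$ and lift them to elements $u_e\in H(Z)$. The equations then hold modulo $T$, and we can make them hold exactly. To do so, choose in each component a spanning tree of the graph whose vertices are equations and whose edges are unknowns. Root it at an equation which contains a constant. Proceeding towards the root, correct each equation by changing the lift of the unknown which joins it to its parent. At the root, change the lift of a constant.

In $M(Z)$ the letters have length $O(L)$ and are $O(R)$-light. The constants have length $O(\delta'L)$ by (ii). If $F$ is small enough in terms of $n$ and $\eta$, Proposition 7.1 gives a solution $u_e'=p_eu_e$ with lengths $O(\eta L)$. Here $p_e\in P$, and $p_e=1$ for the constants.

Denote the image of $p_e$ in $G_Z$ by the same symbol. Under $P\to G_Z$, conjugation by $u_e$ corresponds to conjugation by $\lambda_e$. Hence the elements $p_e\lambda_e\in\Lambda$ also satisfy the equations. For a positively oriented marked edge $e$ starting at $g$, we set
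$$h_Z(e)=\varphi(g)\,p_e\,\varphi(g)^{-1},$$
and we extend this to the $G$-orbit of $Z$ by (v). Doing so for each orbit of domains gives (v)–(vii).

To obtain (viii), apply Lemma 3.2 to the vector $v$ of the numbers $\operatorname{tw}_\alpha(h_Z(e))$. It is indexed by the $O(n)$ orbits of triples $(e,Z,\alpha)$ with $(e,Z)$ marked and $\alpha\subset\partial Z$. Again $B$ takes signed sums around triangles. By (vi) we have $Bv=O(1)$, so $v'=O(\eta L)$ if $F$ is small enough. Multiply $h_Z(e)$ by $\prod_\alpha T_\alpha^{\,v'-v}$. These twists are central in $G_Z$ and act trivially on $M(Z)$, so (v)–(vii) persist.

**Step 3. The deformation.** For an oriented edge $e$, let
$$E(e)=h_{Z_1}(e)\cdots h_{Z_l}(e),$$
where $Z_1,\dots,Z_l$ are the domains marked on $e$, in the order in which their intervals begin. We have $l\le n$. Domains whose intervals meet are disjoint, so their factors commute. Hence ties do not matter, and $E(\bar e)=E(e)^{-1}$. To see that $E$ is a deformation, it remains to check that its product around a triangle is $1$.

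Consider the loop formed by the three hierarchy paths. Let $Z$ be marked on some side. By (i), (ii) and the triangle inequality, it is marked on two or three sides. Its intervals leave two or three complementary arcs in the loop. By (ii) and Lemma 4.3(b), each arc has $D_Z$-diameter $O(\delta'L)$. Any two of the arcs contain the opposite ends of one interval. So points of different arcs are at $D_Z$-distance at least $\delta L/4$.

Let $Z'$ be another domain marked in this triangle, and suppose that it overlaps $Z$. The multicurve $\partial Z'$ is short at all points of its intervals, and any two points of the loop form an $O(R)$-light pair. By Lemma 4.1, the union of the intervals of $Z'$ has $D_Z$-diameter $O(R)$. It therefore lies in a single complementary arc of $Z$. Thus the factors of overlapping domains never alternate as $Z,Z',Z,Z'$ in the cyclic word around the triangle.

Now write this word linearly, and take two factors of one domain $Z$ which are as close together as possible, over all domains. A factor between them belongs to a domain $Z'$ which has no other factor between them. If $Z'$ has no other factor at all, this factor is $1$ by (vi). Otherwise $Z'$ alternates with $Z$, so it is disjoint from $Z$ and the factors commute. We can therefore merge the two factors of $Z$. Merging creates no alternations and preserves (vi). By induction, the whole product is $1$.

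Let $(g_i')$ be the solution given by Lemma 3.1.

**Step 4. The estimates.** Fix an edge $e$ from $x$ to $y$, with hierarchy path $\gamma$. For each marked $Z$ and each $t\in J_Z$, choose $k_Z(t)\in G_Z$ such that $D_Z(x,k_Z(t)\gamma(t))$ is bounded. If $\xi\ge1$, we also make its twisting about the curves of $\partial Z$ bounded.

Let $t$ increase, and follow the marking $k_{Z_1}\cdots k_{Z_l}\gamma(t)$. Here $k_Z=1$ before $J_Z$. During $J_Z$ we call $Z$ *active* and put $k_Z=k_Z(t)$. Afterwards we call $Z$ *finished* and put $k_Z=h_Z(e)$.

The marking goes from $x$ to $E(e)y$ by moves of two kinds. There are at most $2n$ *switches*, in which the time is fixed and one domain becomes active or finished. There are at most $2n+1$ *runs*, in which the time increases while the set of active domains stays the same.

Consider one move, from time $t$ to time $t'\ge t$. Let $\mathcal A$ be the set of domains which are active at its beginning or at its end. Their intervals contain $[t,t']$. So they are pairwise disjoint, and there are $O(1)$ of them. If a finished domain outside $\mathcal A$ stands to the right of some $Z\in\mathcal A$ in the product, then its interval meets $J_Z$, and the two factors commute. So, up to a common translation, the ends of the move are
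$$p=\prod_{Z\in\mathcal A}k_Z\cdot\gamma(t),\qquad p'=\prod_{Z\in\mathcal A}k'_Z\cdot\gamma(t'),$$
where $k_Z$ and $k'_Z$ are the factors before and after the move.

We estimate $d_Y(p,p')$ for every domain $Y$.

1. Let $Y$ be cut by $\partial Z$ for some $Z\in\mathcal A$. All the factors preserve $\partial Z$, so it is short at $p$ and at $p'$. Hence $d_Y(p,p')=O(1)$.
2. Let $Y\sqsubseteq Z\in\mathcal A$. Up to bounded errors, $p$ and $p'$ have the same projections to $Y$ as $k_Z\gamma(t)$ and $k_Z'\gamma(t')$. So $D_Z(p,p')=O(1)$ unless $Z$ is being switched. In that case $D_Z(p,p')=O(\eta L)$ by Lemma 4.3(b) and (vii).
3. Let $\xi\ge1$ and let $Y$ be a boundary annulus of the domain being switched. Then $d_Y(p,p')=O(\eta L)$ by (viii).
4. In all other cases, $d_Y(p,p')=d_Y(\gamma(t),\gamma(t'))+O(1)$.

By the distance formula, a switch has $d(p,p')=O(\eta L)$. For a run we obtain
$$D_W(p,p')=O\big(D_W(\gamma(t),\gamma(t'))+1\big)\quad\text{for every }W,\tag{6}$$
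and $D_W(p,p')=O(1)$ for $W\in\mathcal A$. Take $W=S$ and sum over all moves. Since $n\eta=\tau\le1$, we get
$$d(x,E(e)y)=O(L+n\eta L)=O(L).$$
The constant here depends only on $S$, and this defines $C_0$.

Now let $W_0$ have complexity $\xi$. The switches contribute $O(\tau L)$ to $D_{W_0}(x,E(e)y)$. A run contributes $D_W(p,p')$, where $W$ is a translate of $W_0$ which depends on the run.

If $W$ is marked on $e$, this term is $O(R)$. Indeed, either $W\in\mathcal A$, or (6) and Lemma 4.3(b) apply. If $(e,W)$ has mass at most $\delta'L$, the term is $O(\delta'L)$. Group the remaining runs according to $W$. By (6), (1) and (iii), their total contribution is $O(\tau L+n)$. Therefore
$$D_{W_0}(x,E(e)y)=O(\tau L+n\delta'L)=O(\tau L).$$
Every domain of smaller complexity is nested in a domain of complexity $\xi$, so the same estimate holds for it. The constant in this estimate does not depend on $c$. For large $c$, the right-hand side is at most $\varepsilon L$. ∎

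**Remark 8.2.** The element $g_i'g_i^{-1}$ is a product of elements of groups $G_Z$ with $\xi(Z)=\xi$ and $D_Z(o,g_io)\ge\delta L/2$. The ratio $\delta L/R$ may be assumed to exceed any given constant depending on $S$.

## 9. Proof of Theorem 1.2

We may assume that the system is triangular of size $N$.

Suppose first that $S$ has no boundary. If $S$ is a sphere with at most three punctures, the group is finite. The torus has the same group as the once-punctured torus. So we assume that $k=\xi(S)\ge1$. Define
$$\varepsilon_k=\tfrac12C_0^{-k},\qquad \varepsilon_{j-1}=r(\varepsilon_j,N)\quad(j=k,\dots,0),$$
and let $r_*$ be the least of $\varepsilon_{-1},\dots,\varepsilon_{k-1}$. This is a computable function of $N$.

Choose a solution which minimizes the maximal length $L$ of its letters. Let $b$ bound the lengths of the constants, and suppose that $L>(b+1)/r_*$.

Apply Proposition 8.1 successively for $\xi=0,1,\dots,k$, with $\varepsilon_\xi$ in place of $\varepsilon$ and $C_0^\xi L$ in place of $L$. For $\xi=0$ the lightness hypothesis is empty. For $\xi>0$ it follows from the preceding step, because
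$$\varepsilon_{\xi-1}C_0^{\xi-1}L\le r(\varepsilon_\xi,N)\,C_0^\xi L.$$
The last step, with $W=S$, gives a solution with all lengths at most $\varepsilon_kC_0^kL=L/2$. This is a contradiction. Hence $L\le(b+1)/r_*$, and the theorem follows because $|\cdot|$ is comparable to the word length.

Now let $S_0$ have non-empty boundary. We may assume that it is not a disc with at most one puncture, since then the group is trivial. Glue a one-holed torus to each boundary circle to obtain a surface $S$. Then $\operatorname{Mod}(S_0)$ embeds in $G=\operatorname{Mod}(S)$, and it is undistorted by the distance formula [10]. Choose $o$ with $\partial S_0$ in its base. The preceding argument applies once we know that Proposition 8.1 keeps solutions inside $\operatorname{Mod}(S_0)$.

Let $g_i\in\operatorname{Mod}(S_0)$ and let $Z$ be as in Remark 8.2. The multicurve $\partial S_0$ is short at $o$ and at $g_io$. If it cut $Z$, Lemma 4.1 would give $D_Z(o,g_io)=O(R)$. If $Z$ lay in one of the added tori and were not an annulus about a curve of $\partial S_0$, then $D_Z(o,g_io)$ would be bounded. Both cases are impossible. So $Z$ can be isotoped into $S_0$, and $G_Z\subset\operatorname{Mod}(S_0)$. Thus $g_i'\in\operatorname{Mod}(S_0)$. ∎

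Theorem 1.1 is the case of the disc with $n$ punctures.

## 10. Some applications

### 10.1. Plane curves

**Corollary 10.1.** *For every $n$ there is an algorithm which, given $\beta,\beta_1,\dots,\beta_k\in B_n$, decides whether $\beta$ is a product of conjugates of $\beta_1,\dots,\beta_k$, and finds such a factorization if there is one.*

This is immediate from Theorem 1.2. The $\beta_j$ may be taken to be local braids of plane curve singularities, whose closures are iterated torus links, together with copies of $\sigma_1$. When $\beta$ is the full twist, the algorithm decides whether there is a braid monodromy factorization of degree $n$ with the prescribed singular fibers. When $\beta$ is itself the braid of a singularity, it decides the braid-theoretic necessary condition for a deformation of this singularity into the given ones.

Consider a fiberwise arrangement on a real ruled surface for a curve of degree $n$ over the base, which meets each real fiber in at least $n-2$ real points, counted with multiplicity. It determines a braid in $B_n$. It is realized by a nonsingular real pseudoholomorphic curve if and only if this braid is quasipositive [11, 12]. So Theorem 1.1 gives the following.

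**Corollary 10.2.** *For every $n$, the pseudoholomorphic realizability of such arrangements is decidable.*

### 10.2. Stein fillings

**Corollary 10.3.** *Let $S$ be a disc with holes. There is an algorithm which decides whether the contact manifold supported by the open book with page $S$ and a given monodromy is Stein fillable.*

*Proof.* By Wendl's theorem [21], it is Stein fillable if and only if the monodromy is a product of positive Dehn twists. Fill each hole by a disc with two punctures, and take the exponent sum of the resulting braid. This homomorphism $\operatorname{Mod}(S)\to\mathbb Z$ has the value $2j(2j-1)>0$ on a twist about a curve enclosing $j\ge1$ holes. So it bounds the number of non-trivial twists in a factorization. The conjugacy class of a twist is determined by the set of enclosed holes. We are left with finitely many quadratic equations. ∎

### 10.3. Commutator length and band rank

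**Corollary 10.4.** *For every $S$, commutator length is computable on the commutator subgroup of $\operatorname{Mod}(S)$. For every $n$, one can compute the least number of conjugates of $\sigma_1^{\pm1}$ whose product is a given braid in $B_n$.*

*Proof.* For each $k$, the existence of a factorization with $k$ factors is expressed by finitely many quadratic equations. Test $k=0,1,2,\dots$ in turn. ∎

**Question 10.5.** Is there a single algorithm for all $n$? This would follow from computable bounds, in terms of $S$, for the constants quoted in §§2 and 6. Our function $C(N)$ grows very fast. Is quasipositivity in $B_n$ in the class NP?

**Question 10.6.** Does Theorem 1.2 hold for arbitrary finite systems of equations? Steps 1, 3 and 4 in §8 do not use that the system is quadratic. What is needed is a replacement for Step 2, and in particular for Proposition 7.1.

## References

[1] J. Behrstock, *Asymptotic geometry of the mapping class group and Teichmüller space*, Geom. Topol. **10** (2006), 1523–1578.

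[2] J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, *Geometry and rigidity of mapping class groups*, Geom. Topol. **16** (2012), 781–888.

[3] J. Behrstock, Y. Minsky, *Dimension and rank for mapping class groups*, Ann. of Math. **167** (2008), 1055–1077.

[4] J. Behrstock, Y. Minsky, *Centroids and the rapid decay property in mapping class groups*, J. London Math. Soc. **84** (2011), 765–784.

[5] D. Cimasoni, V. Florens, *Generalized Seifert surfaces and signatures of colored links*, Trans. Amer. Math. Soc. **360** (2008), 1223–1264.

[6] F. Dahmani, K. Fujiwara, *Copies of one-ended groups in mapping class groups*, Groups Geom. Dyn. **3** (2009), 359–377.

[7] V. Diekert, A. Muscholl, *Solvability of equations in graph groups is decidable*, Internat. J. Algebra Comput. **16** (2006), 1047–1069.

[8] R. I. Grigorchuk, I. G. Lysionok, *A description of solutions of quadratic equations in hyperbolic groups*, Internat. J. Algebra Comput. **2** (1992), 237–274.

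[9] H. Masur, Y. Minsky, *Geometry of the complex of curves I: Hyperbolicity*, Invent. Math. **138** (1999), 103–149.

[10] H. Masur, Y. Minsky, *Geometry of the complex of curves II: Hierarchical structure*, Geom. Funct. Anal. **10** (2000), 902–974.

[11] S. Yu. Orevkov, *Link theory and oval arrangements of real algebraic curves*, Topology **38** (1999), 779–810.

[12] S. Yu. Orevkov, *Classification of flexible M-curves of degree 8 up to isotopy*, Geom. Funct. Anal. **12** (2002), 723–755.

[13] S. Yu. Orevkov, *Quasipositivity problem for 3-braids*, Turkish J. Math. **28** (2004), 89–93.

[14] S. Yu. Orevkov, *Algorithmic recognition of quasipositive braids of algebraic length two*, J. Algebra **423** (2015), 1080–1108.

[15] S. Yu. Orevkov, *Algorithmic recognition of quasipositive 4-braids of algebraic length three*, Groups Complex. Cryptol. **7** (2015), 157–173.

[16] S. Yu. Orevkov, *Signatures of iterated torus links*, arXiv:2007.13468.

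[17] E. Rips, Z. Sela, *Structure and rigidity in hyperbolic groups I*, Geom. Funct. Anal. **4** (1994), 337–371.

[18] L. Rudolph, *Algebraic functions and closed braids*, Topology **22** (1983), 191–202.

[19] Z. Sela, *Automorphisms of groups and a higher rank JSJ decomposition I: RAAGs and a higher rank Makanin–Razborov diagram*, Geom. Funct. Anal. **33** (2023).

[20] J. Tao, *Linearly bounded conjugator property for mapping class groups*, Geom. Funct. Anal. **23** (2013), 415–466.

[21] C. Wendl, *Strongly fillable contact manifolds and J-holomorphic foliations*, Duke Math. J. **151** (2010), 337–384.
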